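# On the Number of Periodic Rays Outside Planar Convex Obstacles with Eclipses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The billiard flow outside finitely many disjoint strictly convex obstacles in the plane is singular on its trapped set as soon as a trapped ray grazes an obstacle. Morita proved the prime orbit theorem for this flow under Ikawa's no-eclipse condition, which excludes such rays. We remove this condition, and assume nothing about the position of the obstacles. We show that the topological entropy $h$ of the trapped set is always the exponential growth rate of the number of periodic rays. If $h>0$, we obtain precise results. First, the flow has a finite number $m\ge1$ of ergodic measures of maximal entropy. Second, the number of primitive periodic rays of length at most $L$ is asymptotic to $m\,e^{hL}/(hL)$, and these rays equidistribute towards the average of the $m$ measures. Last, every positive integer $m$ occurs.

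## 1. Introduction

### 1.1. Prime Orbit Theorems and the No-Eclipse Condition

In 1991, Morita [Mo] proved that the periodic rays reflected by three or more disjoint, smooth, strictly convex planar obstacles $K_1,\dots,K_D$ obey the counting law found by Margulis [Ma] for closed geodesics in negative curvature. If $h$ is the topological entropy of the billiard flow on its trapped set, then
$$
\#\{\text{primitive periodic rays of length}\le L\}\sim\frac{e^{hL}}{hL},\qquad L\to\infty. \tag{1.1}
$$
His hypothesis is the no-eclipse condition of Ikawa [Ik]:
$$
\operatorname{conv}(K_i\cup K_j)\cap K_k=\emptyset\quad\text{for all distinct } i,j,k. \tag{H}
$$
Under (H), every sequence of obstacles without immediate repetitions is the itinerary of exactly one trapped ray, and no trapped ray is tangent to an obstacle. The flow is then a suspension over a subshift of finite type, to which the theory of Parry and Pollicott [PP] applies.

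Still under (H), Stoyanov extended (1.1) to higher dimensions [St2] and obtained an exponential error term in the plane [St3]. The same condition underlies recent work on zeta functions and length spectra [CP, Pe]. Delarue, Schütte, and Weich [DSW] require only that no trapped ray be tangent to an obstacle, which still allows a smooth hyperbolic model.

We consider arbitrary configurations. When obstacles hide one another, some itineraries are not realised, and trapped rays may graze. This happens already in the three-disc system of Gaspard and Rice [GR] when the discs are close. Hansen [Ha] studied this regime numerically, describing the missing itineraries by monotone pruning fronts in the sense of [CGP]. The rigorous counting results that we know in this generality are exponential upper bounds [St1, St2, BFK]. To our knowledge, neither an asymptotic formula nor the existence of a measure of maximal entropy had been established.

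Grazing is also the main difficulty for finite horizon Sinai billiards on the torus. There, Baladi and Demers [BD] constructed the unique measure of maximal entropy of the collision map under a sparse recurrence condition, recently removed by Climenhaga and Day [CD]. The flow is treated in [BCD] under a similar condition. The counting bounds behind these results rest on mixing of the smooth invariant measure. No such measure is available for an open billiard, and we shall see that both uniqueness and (1.1) can fail.

### 1.2. Summary of Main Results

Take any finite family of disjoint planar convex obstacles whose boundaries are $C^3$ and positively curved, and suppose that $h>0$.

Theorem 2.1 states that measures of maximal entropy exist, and that the number $m$ of ergodic ones is finite. Theorem 2.2 states that (1.1) holds once its right-hand side is multiplied by $m$, and identifies the limiting distribution of the periodic rays. Grazing periodic rays are exponentially rare, so the formula is the same whether or not they are counted.

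Without any assumption on $h$, the number of periodic rays grows at the exponential rate $h$ (Corollary 2.3). Finally, $m$ can be any positive integer (Proposition 2.4).

### 1.3. Pruning and Shadows — Organisation of the Paper

As in [BFK] and [FL], we unfold rays into geodesics of a CAT(0) space. This space is a planar surface, so the possible pasts of a reflection are linearly ordered, and so are its possible futures. A finite itinerary is thus a point in a product of two ordered sets. We call it *extremal* if one of the four open quadrants at this point contains no realised itinerary. The proof combines two facts.

* Only extremal itineraries can obstruct the gluing of rays (Proposition 3.4). This is the form of the pruning front picture that we need.
* Extremal itineraries lie on four monotone staircases. They are therefore exponentially rare (Lemma 4.2).

The long extremal stretches of an orbit are its *shadows*. Orbits can be cut and reglued at times lying in no shadow, while orbits spending a fixed fraction of their time in shadows are negligible. Comparing the entropy of constrained pieces with the total entropy goes back to Hofbauer [Ho] and Buzzi [Bu]. For billiards, such comparisons appear in the fragmentation lemmas and the uniqueness proof of [BD]. Our version needs no estimate on the distance of an orbit to the singularities.

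Section 2 contains the precise statements. The coding and the pruning lemma are in Section 3, and extremal words are counted in Section 4. In Section 5 we reduce the system, up to negligible sets, to finitely many full shifts on countable alphabets. Section 6 concludes with the help of a counting theorem of Bray, Canary, Kao, and Martone [BCKM].

**Remark 1.1 (Higher Dimensions).** The linear orders are specific to the plane. Our count does apply to balls in $\mathbb R^d$ with coplanar centres, in particular to any three disjoint balls. Indeed, let $y$ be the component of the position orthogonal to the plane of the centres. Then $\langle y,\dot y\rangle$ has derivative $|\dot y|^2$ during a flight, and jumps by a positive multiple of $|y|^2$ at a transversal reflection. So every periodic ray lies in that plane.

**Remark 1.2 (Zero Entropy).** When $h=0$, we prove only subexponential growth. We do not know whether the number of periodic rays must then be finite.

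## 2. Full Statement of Main Results

### 2.1. The Trapped Set and Its Entropy

Let $K=K_1\cup\dots\cup K_D\subset\mathbb R^2$, with $D\ge2$. The $K_i$ are pairwise disjoint compact convex sets bounded by $C^3$ curves of positive curvature.

A *ray* moves at unit speed outside the interior of $K$, along straight lines, with specular reflections on $\partial K$. At a tangency it continues straight on, and we do not count a tangency as a reflection. A ray is *grazing* if it has at least one tangency, and *trapped* if it is bounded in both time directions. The flights between consecutive reflections have length in $[\tau_{\min},\tau_{\max}]$, where $\tau_{\min}>0$ is the least distance between two obstacles and $\tau_{\max}=\operatorname{diam}K$.

Let $\Lambda$ be the set of positions and velocities of trapped rays, with incoming and outgoing vectors identified at reflections. It is a compact metrisable space on which the billiard flow $\Phi$ is continuous. It is nonempty, since a ray bounces between the two closest obstacles. Set
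$$h=h_{\rm top}(\Phi^1|_\Lambda).$$
Let $\mathcal P(L)$ be the set of primitive periodic orbits $\gamma$ of $\Phi$ with length $\ell(\gamma)\le L$. We write $\delta_\gamma$ for the invariant probability measure on $\gamma$.

### 2.2. Measures of Maximal Entropy — Counting Periodic Rays

**Theorem 2.1 (Measures of Maximal Entropy).** *If $h>0$, then $\Phi|_\Lambda$ has at least one, and only finitely many, ergodic invariant probability measures $\mu_1,\dots,\mu_m$ of entropy $h$. Each gives zero mass to the grazing rays.*

**Theorem 2.2 (Prime Orbit Theorem).** *If $h>0$, then, as $L\to\infty$,*
$$
\#\mathcal P(L)\sim m\,\frac{e^{hL}}{hL},
\qquad
\frac1{\#\mathcal P(L)}\sum_{\gamma\in\mathcal P(L)}\delta_\gamma\longrightarrow\frac1m\sum_{i=1}^m\mu_i\quad\text{weakly}.
$$
*The number of grazing rays in $\mathcal P(L)$ is $O(e^{sL})$ for some $s<h$.*

**Corollary 2.3 (Growth Rate).** *For every $K$, we have $\lim_{L\to\infty}\frac1L\log\#\mathcal P(L)=h$.*

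These statements are deduced in Section 6 from Proposition 5.2 and Lemma 5.3.

### 2.3. On the Condition $h>0$ and the Multiplicity $m$

Suppose that there are three obstacles such that the convex hull of any two of them meets no other obstacle. Then $\Lambda$ contains the trapped set of these three obstacles, so $h>0$ by [Mo], however the remaining obstacles are placed.

**Proposition 2.4 (All Multiplicities Occur).** *For every $m\ge1$ there are $2m+1$ disjoint discs with $h>0$ and exactly $m$ ergodic measures of maximal entropy.*

*Proof.* Let $K_0$ be the unit disc, $\alpha=\pi/(3m)$, and $R=1/\cos\alpha$. For $0\le j<m$, place a pair of discs of radius $\epsilon$ with centres at distance $R$ from the origin and at polar angles $2\pi j/m\pm\alpha/2$.

The chord joining the centres of a pair misses $K_0$. The convex hull of $K_0$ and one centre contains no other centre. So for small $\epsilon$, each pair together with $K_0$ satisfies (H), and the three convex hulls involved meet no other disc.

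Each centre sees an arc of $\partial K_0$ of angular half-width $\alpha$. Centres from different pairs are at angular distance at least $5\alpha$. Hence they see disjoint arcs, and the segment joining them crosses the interior of $K_0$. For small $\epsilon$, no ray passes from one pair to another, either directly or after a reflection on $K_0$.

Thus $\Lambda$ is the disjoint union of $m$ congruent trapped sets satisfying (H). By the coding in [Mo], each has positive entropy and a unique measure of maximal entropy. ∎

## 3. The Coding and the Pruning Lemma

### 3.1. Unfolding

Let $Q$ be a large closed disc containing $K$ in its interior, with the interior of $K$ removed. Let $M$ consist of two copies of $Q$ glued along $\partial K$, with the length metric.

Closed Jordan domains are CAT(0) in their length metric [Bi], and $\partial K$ is locally convex in $Q$. By the gluing and Cartan–Hadamard theorems [BH, II.11.1 and II.4.1], the universal cover $\widetilde M$ is CAT(0). (See [FL] for the same construction on the torus.) In particular, local geodesics of $\widetilde M$ are geodesics, and two points are joined by a unique geodesic.

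The lifts of the curves $\partial K_i$ are geodesic lines, called *walls*. They cut $\widetilde M$ into *chambers*, each a copy of the universal cover of $Q$, and the dual graph is a tree. Let $\Gamma$ be the group of isometries of $\widetilde M$ that preserve the projection to $Q$. It acts properly and cocompactly, and is transitive on chambers.

Geodesic lines avoid the lifts of the outer circle, which is strictly convex. The first variation formula gives the following description.

> **(G)** A unit-speed curve avoiding the outer boundary is a geodesic if and only if its projection consists of straight segments and arcs of $\partial K$, and is $C^1$ except where it meets $\partial K$ transversally. At such a point the projection must obey the law of reflection, and the curve must change chamber.

For sufficiency, note that the $C^1$ pieces are locally shortest already in $Q$. At a transversal reflection on $K_i$ between points $a$ and $b$, the reflection point minimises the convex function $|a-p|+|p-b|$ over $p\in K_i$.

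Next, give $Q$ an auxiliary hyperbolic metric with geodesic boundary. This identifies $\widetilde M$, equivariantly and quasi-isometrically, with a convex subset of the Poincaré disc. Its closure $\overline M$ is a closed topological disc. We record three standard consequences.

* Distinct walls have no common end, and only finitely many walls have Euclidean diameter greater than a given positive number.
* An element of $\Gamma$ preserving each of two distinct walls of a chamber is trivial.
* $\widetilde M$ is Gromov hyperbolic, so any two distinct ideal points are joined by a geodesic line [BH, III.H.3].

The word geodesic always refers to the CAT(0) metric. A geodesic line cuts $\overline M$ into two closed discs, called its *sides*.

**Lemma 3.1 (Convexity of Sides).** *Let $\Delta$ be a side of a geodesic line $\alpha$. A geodesic line or half-line whose endpoints lie in $\Delta$, and are not ends of $\alpha$, is contained in $\Delta$.*

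*Proof.* An excursion outside $\Delta$ would be a second geodesic between two points of $\alpha$. ∎

### 3.2. The Coding

A *gallery* is a sequence of walls $(b_t)_{t\in\mathbb Z}$ in which $b_t$ and $b_{t+1}$ are distinct walls of one chamber, and $b_t$ separates $b_{t-1}$ from $b_{t+1}$. As $t\to-\infty$ and $t\to+\infty$, the walls shrink to two ideal points, the *past end* and the *future end* of the gallery.

We lift a trapped ray to $\widetilde M$ by changing chamber at each reflection, but not at tangencies. The lift is unique up to $\Gamma$, and is a geodesic by (G). The walls that it crosses form a gallery with the same ends.

A *symbol* is the $\Gamma$-orbit of a triple $(b_{t-1},b_t,b_{t+1})$ crossed by a lifted trapped ray. There are finitely many symbols, because flights are bounded and $\Gamma$ is cocompact. One symbol may be followed by another if they have representatives $(b_{-1},b_0,b_1)$ and $(b_0,b_1,b_2)$. This defines a subshift of finite type $(\Sigma,\sigma)$. Once a representative of one symbol is chosen, a word of $\Sigma$ determines all its walls, and a point of $\Sigma$ determines a gallery.

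Let $X\subset\Sigma$ be the set of codes of trapped rays with a marked reflection, and let $\overline X$ be its closure. Let $\mathcal L_n$ be the set of words of length $n$ occurring in $X$, and $\mathcal L=\bigcup_n\mathcal L_n$.

The following estimate is a variant of the exponential instability proved in [St2]. We write $p_t$ for the reflection points of a ray and $v_t$ for its outgoing velocities.

**Lemma 3.2 (Hölder Continuity).** *There are $C>0$ and $\theta\in(0,1)$ with the following property. If two trapped rays reflect on the same obstacles at all times $|t|\le n$, then $|p_0-p_0'|+|v_0-v_0'|\le C\theta^n$.*

*Proof.* Put
$$G_t=\langle p_t-p_t',\,v_{t-1}-v_{t-1}'\rangle,\qquad F_t=\langle p_t-p_t',\,v_t-v_t'\rangle.$$
If $\tau_t,\tau_t'$ are the flight times, then
$$G_{t+1}-F_t=\tfrac12(\tau_t+\tau_t')|v_t-v_t'|^2\ge\tau_{\min}|v_t-v_t'|^2 .$$
We have $v_t-v_{t-1}=2\cos\varphi_t\,\mathbf n(p_t)$, where $\mathbf n$ is the outward normal and $\varphi_t$ is the angle of incidence. Positive curvature gives $\langle p-p',\mathbf n(p)\rangle\ge c|p-p'|^2$ for $p,p'$ on the same obstacle. Hence, for $|t|\le n$,
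$$F_t-G_t\ge 2c\cos\varphi_t\,|p_t-p_t'|^2 .$$
So $G_t\le F_t\le G_{t+1}$, and also $|G_t|\le2\tau_{\max}$.

Fix $n_0>2\tau_{\max}/\tau_{\min}$, and call $t$ *steep* if $\cos\varphi_t\ge1/(4n_0)$. Any $n_0$ consecutive times include a steep one. Otherwise the velocity would stay within $1/2$ of its initial value, and the ray would advance by more than $\operatorname{diam}K$.

At a steep time,
$$
|p_t-p_t'|^2+|v_t-v_t'|^2\le C(G_{t+1}-G_t). \tag{3.1}
$$
The left side bounds $|F_t|$, so $\max(|G_t|,|G_{t+1}|)\le C'(G_{t+1}-G_t)$. Thus a positive value of $G$ is multiplied by at least $1+1/C'$ at every later steep time. A negative value grows in modulus in the same way towards the past. Since $G$ is bounded, $|G_t|\le C\theta_1^n$ for $|t|\le n_0$, with $\theta_1<1$.

By (3.1), the two rays are exponentially close at a steep time in $(-n_0,0]$. Finally, the point where an oriented line enters a given obstacle is a $\frac12$-Hölder function of the line, by positive curvature. Applying this at most $n_0$ times proves the lemma. ∎

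The coding is therefore a Borel injection. The flight time after the marked reflection extends to a Hölder function $\tau:\overline X\to[\tau_{\min},\tau_{\max}]$, and $\Phi|_\Lambda$ is Borel isomorphic to the suspension of $\sigma|_X$ under $\tau$.

Let $h_*\ge0$ be the number for which $-h_*\tau$ has zero topological pressure on $\overline X$. Abramov's formula and the variational principle give
$$
h=\sup_{\nu(X)=1}\frac{h_\nu(\sigma)}{\int\tau\,d\nu}\ \le\ \max_{\nu(\overline X)=1}\frac{h_\nu(\sigma)}{\int\tau\,d\nu}=h_* , \tag{3.2}
$$
where $\nu$ ranges over invariant probability measures. The maximum is attained because $\overline X$ is a subshift on a finite alphabet. We call a measure attaining it *maximal*.

### 3.3. The Pruning Lemma

For each symbol $a$, fix a representative $(b_{-1},b_0,b_1)$, and call one end of $b_0$ *left* and the other *right*. These two points cut $\partial\overline M$ into a past arc and a future arc, each running from right to left.

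A word $w_0\dots w_k$ of $\Sigma$ with $w_0=a$ determines the wall $b_{k+1}$, and hence the subarc of the future arc lying behind that wall. Distinct words of the same length give distinct walls at the same distance from $b_0$ in the dual tree. Their subarcs are therefore disjoint, and the words are linearly ordered from right to left. The words $w_{-k}\dots w_0$ with $w_0=a$ are ordered in the same way, using the past arc.

A strict inequality between two words passes to their extensions of equal length, and to the ends of any galleries extending them.

**Definition 3.3 (Interior and Extremal Words).** A word $w=w_{-k}\dots w_k$ of $\Sigma$ has *radius* $k$, *past* $w_{-k}\dots w_0$, and *future* $w_0\dots w_k$. It is *interior* if, for each of the four pairs $(\varsigma,\varsigma')\in\{\text{left},\text{right}\}^2$, there is $w'\in\mathcal L_{2k+1}$ such that

* $w_0'=w_0$;
* the past of $w'$ lies strictly on side $\varsigma$ of the past of $w$;
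* the future of $w'$ lies strictly on side $\varsigma'$ of the future of $w$.

A word of $\mathcal L_{2k+1}$ that is not interior is *extremal*.

A symmetric extension of an interior word is interior. For $x\in\Sigma$, set
$$\rho_j(x)=\sup\{k\ge0: x_{[j-k,j+k]}\text{ is not interior}\}\in[0,\infty].$$

**Proposition 3.4 (Pruning Lemma).** *If $x\in\Sigma$ and $\rho_j(x)<\infty$ for all $j$, then $x$ is the code of a non-grazing trapped ray.*

*Proof.* Let $(b_t)$ be a gallery of $x$, and let $\gamma$ be a geodesic from its past end $\xi$ to its future end $\eta$. We examine $\gamma$ from $b_0$ to $b_1$. The same argument applies at every time.

Since $\rho_0(x)<\infty$, there are four lifted trapped rays crossing $b_{-1},b_0,b_1$ whose ends lie strictly on any prescribed sides of $\xi$ and $\eta$. We call them *barriers*.

*Step 1: $\gamma$ crosses $b_0$ transversally.* By uniqueness of geodesics, $\gamma\cap b_0$ is a point or a compact segment. Let $p^-$ and $p^+$ be its first and last points. If the crossing is not transversal, then by (G) $\gamma$ runs tangentially to $b_0$, say towards its left end.

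Take the barrier $\alpha$ with future end to the left of $\eta$ and past end to the right of $\xi$. It crosses $b_0$ transversally at a point $q$. Let $\gamma_1$ follow $b_0$ from its right end to $p^+$, and then follow $\gamma$. By (G), $\gamma_1$ is a geodesic. Let $\Delta$ be its side containing the left end of $b_0$. This side contains the whole past side of $b_0$, and also the future end of $\alpha$.

Suppose that $q\in\gamma_1$. By Lemma 3.1, $\alpha$ stays in $\Delta$ after $q$. But $\gamma_1$ is tangent to $b_0$ at $q$, so $\alpha$ crosses $\gamma_1$ transversally there and leaves $\Delta$. This contradiction shows that $q$ lies strictly to the left of $p^+$.

Reversing time and exchanging left and right, we find that $q$ lies strictly to the right of $p^-$. This is impossible, since $p^+$ is equal to, or to the left of, $p^-$.

*Step 2: $\gamma$ follows no other wall.* Let $b\ne b_0,b_1$ be a wall of the chamber between $b_0$ and $b_1$. By Lemma 3.1, $\gamma$ does not cross $b$. Both ends of $b$ lie on the same side of the arc behind $b_1$, say on the right.

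Take the barrier $\alpha$ with both ends to the right of those of $\gamma$. Its future end lies behind $b_1$. By Lemma 3.1, $b$ lies in the right side of $\alpha$, while $\gamma$ lies in the left side. Hence
$$
\gamma\cap b\subset\alpha\cap b. \tag{3.3}
$$
Since $\alpha$ is a lifted ray, this set has at most one point.

*Step 3: Conclusion.* By Steps 1 and 2 at all times, together with (G), $\gamma$ is the lift of a trapped ray with code $x$. If $\gamma$ touched a wall $b$ as in Step 2, then by (3.3) $\gamma$ and $\alpha$ would be tangent to $b$ at the same point. They would share their whole flight from $b_0$ to $b_1$, and so be the same lifted ray. But their ends differ. ∎

## 4. Extremal Words and Good Times

*In Sections 4 and 5, we assume that $h_*>0$.*

### 4.1. Weights and Negligible Sets

Write $S_n\tau=\sum_{j=0}^{n-1}\tau\circ\sigma^j$. For $w\in\mathcal L_n$ and $s>0$, put
$$W_s(w)=\max\{e^{-sS_n\tau(x)}:x\in\overline X,\ x_{[0,n)}=w\},\qquad W=W_{h_*}.$$
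Since $\tau$ is Hölder, there is $C_0$ such that, whenever $w_1\cdots w_k\in\mathcal L$,
$$
\prod_{i=1}^k e^{-sC_0}W_s(w_i)\le W_s(w_1\cdots w_k)\le\prod_{i=1}^kW_s(w_i). \tag{4.1}
$$
By the definition of $h_*$,
$$
Z_n:=\sum_{w\in\mathcal L_n}W(w)=e^{o(n)}. \tag{4.2}
$$

A set $\mathcal N\subset\mathcal L$ is *negligible* if $\sum_{w\in\mathcal N}W_s(w)<\infty$ for some $s\in(0,h_*)$. As $\tau$ is bounded above and below, this is equivalent to exponential decay of $\sum_{w\in\mathcal N\cap\mathcal L_n}W(w)$.

If $x\in\overline X$ has least period $n$, we call $x_{[0,n)}$ a *period word* of its orbit, and $S_n\tau(x)$ its *length*.

**Lemma 4.1.** *Let $\mathcal N$ be negligible.*

*(a) The number of periodic orbits of length at most $L$ with a period word in $\mathcal N$ is $O(e^{sL})$ for some $s<h_*$.*

*(b) If $\nu$ is ergodic and maximal, then for $\nu$-almost every $x$ we have $x_{[0,n)}\in\mathcal N$ for only finitely many $n$.*

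*Proof.* Each orbit in (a) contributes at least $e^{-sL}$ to $\sum_{\mathcal N}W_s$.

For (b), choose $c>0$ with $\sum_{w\in\mathcal N}e^{c|w|}W(w)<\infty$. We have $h_\nu(\sigma)=h_*\int\tau\,d\nu$. So, by the Shannon–McMillan–Breiman and Birkhoff theorems, almost every $x$ satisfies
$$\nu[x_{[0,n)}]\le e^{cn}W(x_{[0,n)})$$
for all large $n$. The cylinders of words in $\mathcal N$ that satisfy this inequality have summable measures, and the Borel–Cantelli lemma applies. ∎

### 4.2. Growth of Extremal Words

**Lemma 4.2 (Staircase Bound).** *The extremal words of radius $k$ have total weight $W$ at most $8Z_{k+1}e^{-h_*\tau_{\min}k}$.*

*Proof.* Fix the central symbol and one of the four pairs of sides. Let $E$ be the set of words in $\mathcal L_{2k+1}$ with this centre for which Definition 3.3 fails for this pair. Write words as pairs $(u,v)$ of a past and a future. Reversing the orders if necessary, $E$ contains no two elements $(u,v)$ and $(u',v')$ with $u<u'$ and $v<v'$.

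Each $(u,v)\in E$ either has the largest $v$ among the elements of $E$ with past $u$, or has the smallest $u$ among those with future $v$. Otherwise $E$ would contain $(u',v)$ and $(u,v')$ with $u'<u$ and $v<v'$.

The elements of the first kind are determined by $u$, and have weight at most $W(u)e^{-h_*\tau_{\min}k}$. Those of the second kind are determined by $v$, and have weight at most $W(v)e^{-h_*\tau_{\min}k}$. Sum over the central symbols and the four pairs of sides. ∎

For $N\ge1$, let $\mathcal B_N$ be the set of words $w\in\mathcal L$ containing disjoint extremal subwords, each of radius at least $N$, of total length at least $|w|/5$.

**Lemma 4.3 (Fragmentation).** *For $N$ large enough, $\mathcal B_N$ is negligible.*

*Proof.* Let $c=h_*\tau_{\min}/4$ and $\epsilon=c/20$. By (4.2), there is $C_\epsilon\ge1$ with $Z_j\le C_\epsilon e^{\epsilon j}$ for all $j$. By Lemma 4.2, for large $N$ the extremal words of any radius $k\ge N$ have total weight at most $e^{-c(2k+1)}$.

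Consider words of length $n$, and fix the positions of the $r\le n/(2N)$ extremal subwords. Cut at these positions and use (4.1). The corresponding words of $\mathcal B_N$ have total weight at most $C_\epsilon^{r+1}e^{\epsilon n}e^{-cn/5}$.

The positions are determined by their $2r$ endpoints. So the number of choices is at most $\sum_{j\le n/N}\binom nj\le(eN)^{n/N}$. If $(eNC_\epsilon)^{1/N}\le e^{\epsilon}$, we obtain
$$\sum_{w\in\mathcal B_N\cap\mathcal L_n}W(w)\le C_\epsilon e^{-cn/10}.\qquad∎$$

We fix such an $N$, and write $\mathcal B=\mathcal B_N$.

### 4.3. Shadows and Good Times

A *shadow* of $x\in\Sigma$ is an interval of integers $[j-k,j+k]$ with $N\le k\le\rho_j(x)$. A time $t$ is *good* for $x$ if it lies in no shadow, that is, if
$$
\rho_j(x)<\max\{N,|j-t|\}\quad\text{for all }j\in\mathbb Z. \tag{4.3}
$$
By Proposition 3.4, any sequence with a good time is the code of a non-grazing trapped ray. For $x\in\overline X$, the word read on a shadow is extremal.

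**Lemma 4.4 (Abundance of Good Times).**

*(a) Every ergodic maximal measure gives positive mass to the sequences for which $0$ is good.*

*(b) With finitely many exceptions, every periodic orbit in $\overline X$ without good times has a period word in $\mathcal B$.*

*(c) If $0$ and $n\ge2$ are consecutive good times of $x$, then $x_{[0,n)}\in\mathcal B$.*

*Proof.* A finite family of intervals has a disjoint subfamily covering at least half of its union. To see this, take a minimal subcover and keep every other interval. We use this fact in all three parts.

(a) Suppose that the claim fails. Then almost every $x$ has no good time. For large $k$, the time $0$ lies in a shadow of radius at most $k$ with probability greater than $3/4$. By Birkhoff's theorem, almost surely the shadows contained in $[0,n)$ cover at least $n/2$ times for all large $n$. So $x_{[0,n)}\in\mathcal B$ for all large $n$, contradicting Lemma 4.1(b).

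(b) Let the period $n$ be large, and put $k=\lceil n/8\rceil\ge N$. If $\rho_j\ge k$ for some $j$, then a period word contains an extremal word of length $2k+1\ge n/4$. Otherwise every shadow has diameter less than $n/4$. Then the shadows meeting $[n/4,3n/4)$ lie in $[0,n)$, and cover at least $n/2-1$ times.

(c) Each of $1,\dots,n-1$ lies in a shadow, and no shadow contains $0$ or $n$. ∎

## 5. Reduction to Full Shifts

### 5.1. The Graph of Good Times

We define a directed graph $\mathcal G$. Its vertices are the words $x_{[-N,N]}$ for which $0$ is good for $x$. Its edges are the words $x_{[-N,n+N]}$ for which $0<n$ are consecutive good times of $x$. Such an edge goes from $x_{[-N,N]}$ to $x_{[n-N,n+N]}$, and its *core* is $x_{[0,n)}$. There are finitely many vertices and countably many edges.

The core of a path is the concatenation of the cores of its edges, and its weight is the weight of its core. Only boundedly many edges share a core. So Lemmas 4.3 and 4.4(c) give
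$$
\sum_{e\text{ edge}}W_{s_1}(e)<\infty\quad\text{for some }s_1<h_*. \tag{5.1}
$$

**Lemma 5.1 (Markov Property).** *The core of any bi-infinite path in $\mathcal G$ is the code of a non-grazing trapped ray. Its good times are exactly the junctions between consecutive edges.*

*Proof.* Let $0<n$ be consecutive good times of $x$. For $0\le j\le n$, put $k_j=\max\{N,\min(j,n-j)\}$. By (4.3), $\rho_j(x)<k_j$. Since $[j-k_j,j+k_j]\subset[-N,n+N]$, the number $\rho_j(x)$ is determined by the edge $x_{[-N,n+N]}$.

Consecutive edges of a path agree on their overlap, so they glue to a sequence $z\in\Sigma$. Each $\rho_j(z)$ has the value read on the edge containing $j$. In particular, $\rho_j(z)<\max\{N,|j-t|\}$ for the junction $t$ nearest to $j$, and hence for all junctions. So all junctions are good, and Proposition 3.4 applies to $z$.

Finally, a time in $(0,n)$ lies in a shadow of $x$ contained in $(0,n)$. This is also a shadow of $z$, so $z$ has no other good times. ∎

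It follows that a finite path in a strongly connected component is determined by its core and its two end vertices. Indeed, two such paths, extended by the same half-infinite paths, spell the same sequence, and so have the same junctions.

### 5.2. Inducing on a Marker

We say that an invariant Borel set $X'\subset X$ is a *tower over the full shift* $\mathcal R^{\mathbb Z}$ if the following holds. Each letter of $\mathcal R$ has a core in $\mathcal L$. Concatenating cores identifies $\mathcal R^{\mathbb Z}$ with a subset of $X'$ that every orbit of $X'$ visits infinitely often in both directions, and the shift on $\mathcal R^{\mathbb Z}$ is the first return map.

**Proposition 5.2 (Finitely Many Full Shifts).** *There are disjoint invariant Borel sets $X_1,\dots,X_J\subset X$, consisting of codes of non-grazing rays, with the following properties.*

*(a) Each $X_i$ is a tower over a full shift $\mathcal R_i^{\mathbb Z}$ with countable alphabet.*

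*(b) The abscissa of convergence of $\sum_{\mathbf r\in\mathcal R_i}W_s(\mathbf r)$ lies in $(0,h_*)$.*

*(c) Every ergodic maximal measure is carried by some $X_i$. The number of periodic orbits in $\overline X\setminus\bigcup_iX_i$ of length at most $L$ is $O(e^{sL})$ for some $s<h_*$.*

*Proof.* The graph $\mathcal G$ has finitely many strongly connected components. We discard those that have no edge or consist of a single cycle. Fix one of the others. All paths below lie in it.

*Step 1: The marker.* There are two distinct closed paths $\mathbf a,\mathbf b$ with the same base vertex and the same number of edges. They have $2^k$ concatenations with $k$ factors. Only $O(2^{k/2})$ of these occur inside concatenations of $\mathbf{aa}$ and $\mathbf{bb}$. Fix one that does not, and call it $\mathbf u$.

Let $\mathcal R_i$ be the set of nonempty paths $\mathbf r$ such that $\mathbf{ru}$ contains exactly two occurrences of $\mathbf u$, one at its start and one at its end. These paths can be concatenated freely, and in a bi-infinite concatenation $\mathbf u$ occurs exactly at the start of each factor.

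Let $X_i$ consist of the sequences spelled by paths in which $\mathbf u$ occurs infinitely often in both directions. Lemma 5.1 gives (a), and shows that the sets $X_i$ from different components are disjoint.

*Step 2: Comparison of two series.* Let
$$F(s)=\sum_{\mathbf r\in\mathcal R_i}W_s(\mathbf r),\qquad R(s)=\sum_{k\ge1}R_k(s),$$
where $R_k(s)$ is the total weight $W_s$ of the paths with $k$ edges that avoid $\mathbf u$. Removing the first edge of $\mathbf r\in\mathcal R_i$, which is the first edge of $\mathbf u$, leaves a path avoiding $\mathbf u$. So $F(s)\le1+R(s)$.

Conversely, let $\mathbf w$ avoid $\mathbf u$. Form a path $\mathbf{upwqu}$, with connecting paths $\mathbf p,\mathbf q$ taken from a fixed finite set. Consider the last occurrence of $\mathbf u$ that starts before $\mathbf w$, and the next occurrence, which must end after $\mathbf w$. They determine $\mathbf r\in\mathcal R_i$ with $\mathbf{ru}=\mathbf p'\mathbf w\mathbf q'$, where $\mathbf p',\mathbf q'$ range over a fixed finite set. The map $\mathbf w\mapsto\mathbf r$ is bounded-to-one, so (4.1) gives $R(s)\le C_sF(s)$.

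Thus $F$ and $R$ converge for the same $s>0$.

*Step 3: Proof of (b).* The concatenations of $\mathbf{aa}$ and $\mathbf{bb}$ show that $R(s)=\infty$ for small $s>0$.

Next, $F(h_*)<\infty$. Otherwise, finitely many letters of $\mathcal R_i$ would have total weight at least $2e^{h_*C_0}$. Their concatenations with $k$ factors have distinct cores of length $O(k)$. By (4.1), these would have total weight at least $2^k$, contradicting (4.2).

Hence $R(h_*)<\infty$, and $R_k(h_*)<1$ for some $k$. By (5.1) and dominated convergence, $R_k(s)<1$ for some $s\in(s_1,h_*)$. The sequence $R_k(s)$ is finite and submultiplicative, so $R(s)<\infty$. This proves (b). It also shows that the cores of the paths avoiding $\mathbf u$ form a negligible set.

*Step 4: Proof of (c).* A periodic orbit outside $\bigcup_iX_i$ either has no good time, or comes from a discarded cycle, or comes from a closed path avoiding the marker of its component. Lemma 4.4(b), Step 3, and Lemma 4.1(a) give the required bound.

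Let $\nu$ be ergodic and maximal. By Lemma 4.4(a) and ergodicity, almost every sequence is spelled by a bi-infinite path. By recurrence this path stays in one strongly connected component, which is almost surely the same. The component is not a cycle, because $h_\nu(\sigma)>0$.

Suppose that its marker almost surely never occurs. Then, on the set of positive measure where $0$ is good, $x_{[0,n)}$ is infinitely often the core of a path avoiding the marker. This contradicts Lemma 4.1(b). So the marker occurs almost surely infinitely often in both directions, and $\nu(X_i)=1$. ∎

### 5.3. Non-Arithmeticity of the Lengths

We shorten two crossing geodesics, in the spirit of Dal'bo's argument for negatively curved surfaces [Da].

**Lemma 5.3.** *For each $i$, the lengths of the periodic orbits in $X_i$ generate a dense subgroup of $\mathbb R$.*

*Proof.* For a word $A$ over $\mathcal R_i$, let $\ell(A)$ be the length travelled during one copy of $A$ by the ray coded by $A^\infty$. This number lies in the subgroup in question.

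All the codes $A^\infty$ have the same symbol at time $0$. We lift them to geodesics $\gamma_A$ crossing the same walls $b_{-1},b_0,b_1$. Let $g_A\in\Gamma$ shift the gallery of $\gamma_A$ by one copy of $A$. Then $g_A$ translates $\gamma_A$ by $\ell(A)$, and $g_{AB}=g_Ag_B$.

Take distinct letters $\mathbf r,\mathbf r'$, and put $\mathbf c=\mathbf{rr}'$ and $\mathbf d=\mathbf r'\mathbf r$. Their cores are distinct words of equal length. Consider the two pairs
$$(\mathbf r^n\mathbf{cc}\,\mathbf r^n,\ \mathbf r^n\mathbf{dd}\,\mathbf r^n)\qquad\text{and}\qquad(\mathbf r^n\mathbf{dc}\,\mathbf r^n,\ \mathbf r^n\mathbf{cd}\,\mathbf r^n).$$
The past ends are ordered in the same way in both pairs, while the future ends are ordered in opposite ways. So for one of the pairs, say $(A,B)$, the ends of $\gamma_A$ and $\gamma_B$ are linked on $\partial\overline M$. These geodesics therefore meet at a point $p$.

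Follow $\gamma_A$ from $g_A^{-1}p$ to $p$, and then $\gamma_B$ from $p$ to $g_Bp$. This path is not a geodesic. Otherwise, by (G), the two non-grazing rays would coincide after $p$, and have the same future end.

An isometry that translates a geodesic line by $\ell$ moves every point by at least $\ell$, as one sees by iterating it. Hence
$$\ell(AB)\le d(p,g_Ag_Bp)=d(g_A^{-1}p,g_Bp)<\ell(A)+\ell(B).$$

On the other hand, the codes $(AB)^\infty$ and $A^\infty$ agree on the core of $A$ and on at least $n$ further symbols on each side. The same holds for $B$. Since $\tau$ is Hölder,
$$0<\ell(A)+\ell(B)-\ell(AB)\le C\theta^n .$$
As $n$ is arbitrary, the subgroup is dense. ∎

## 6. Proofs of Theorems 2.1 and 2.2

### 6.1. Counting on a Countable Full Shift

We recall the results that we need on a one-sided full shift with countable alphabet. A function $f$ is *locally Hölder* if, for some $C$ and $\vartheta<1$, we have $|f(y)-f(y')|\le C\vartheta^k$ whenever $y$ and $y'$ have the same first $k\ge1$ letters. It is *eventually positive* if $S_kf$ is bounded below by a positive constant for all large $k$.

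Let $s_0(f)$ be the abscissa of convergence of $\sum_a\exp(-s\sup_{[a]}f)$, the sum being over letters. The pressure of a locally Hölder function $g$ is
$$P(g)=\lim_{k\to\infty}\frac1k\log\sum_{\sigma^ky=y}e^{S_kg(y)}.$$

**Theorem 6.1 ([MU], [BCKM]).** *Let $f$ be locally Hölder and eventually positive, and let $0<s_0(f)<s$.*

*(i) $P(-sf)$ is finite. It is the maximum of $h_\nu(\sigma)-s\int f\,d\nu$ over the invariant probability measures with $\int f\,d\nu<\infty$. The maximum is attained by a unique measure $\nu_s$, which is ergodic.*

*(ii) If $g$ is locally Hölder and $|g|\le C(1+|f|)$, then $\lambda\mapsto P(-sf+\lambda g)$ is analytic near $0$, with derivative $\int g\,d\nu_s$ at $0$.*

*(iii) Suppose that $P(-sf)=0$, and that the sums of $f$ over periodic orbits do not lie in a cyclic group. Then the number of primitive periodic orbits with $f$-sum at most $L$ is asymptotic to $e^{sL}/(sL)$.*

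Parts (i) and (ii) are in [MU, Chapter 2]; see also [BCKM, Theorems 2.3 and 2.4]. Part (iii) is [BCKM, Theorem A and Corollary 1.1].

For $y\in\mathcal R_i^{\mathbb Z}$, let $\hat\tau(y)$ be the sum of $\tau$ over the core of $y_0$. By Lemma 3.2, $|\hat\tau(y)-\hat\tau(y')|\le C\theta^k$ whenever $y$ and $y'$ agree on $[-k,k]$, for all $k\ge0$.

We make $\hat\tau$ one-sided by Sinai's construction [PP, Proposition 1.2]. Let $y^*$ be obtained from $y$ by replacing all negative coordinates with a fixed letter. Then
$$u(y)=\sum_{j\ge0}\big(\hat\tau(\sigma^jy)-\hat\tau(\sigma^jy^*)\big)$$
is bounded, and $f_i=\hat\tau-u+u\circ\sigma$ is a locally Hölder function of the nonnegative coordinates.

The function $f_i$ is eventually positive, and its sums over periodic orbits are the lengths of the corresponding rays. By Proposition 5.2(b), $0<s_0(f_i)<h_*$.

### 6.2. Measures of Maximal Entropy

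*Proof of Theorem 2.1.* By (3.2), $h>0$ implies $h_*>0$. We use only the latter inequality.

By the formulas of Kac and Abramov, the invariant probability measures $\nu$ on $X_i$ correspond bijectively to the invariant probability measures $\hat\nu$ on the full shift with $\int f_i\,d\hat\nu<\infty$. Moreover,
$$\frac{h_\nu(\sigma)}{\int\tau\,d\nu}=\frac{h_{\hat\nu}(\sigma)}{\int f_i\,d\hat\nu}.$$
So (3.2) and Theorem 6.1(i) give $P(-h_*f_i)\le0$. The set $X_i$ carries exactly one maximal measure if equality holds, and none otherwise.

Renumber so that equality holds precisely for $i\le m$. Ergodic maximal measures exist, and by Proposition 5.2(c) each is carried by some $X_i$. Thus $m\ge1$, and there are exactly $m$ of them, say $\nu_1,\dots,\nu_m$.

These measures are carried by $X$, so (3.2) gives $h=h_*$. Their suspensions $\mu_1,\dots,\mu_m$ are therefore exactly the ergodic measures of maximal entropy of $\Phi|_\Lambda$. They are carried by non-grazing rays. ∎

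### 6.3. Counting and Equidistribution

*Proof of Theorem 2.2.* We have $h=h_*$. By Proposition 5.2(c), the rays of $\mathcal P(L)$ coded outside $\bigcup_iX_i$ number $O(e^{sL})$ for some $s<h$. They include all grazing periodic rays.

Let $i>m$. By Theorem 6.1(ii), $P(-sf_i)<0$ for some $s<h$. So $\sum e^{-s\ell(\gamma)}$ converges over the periodic rays coded in $X_i$, and these also contribute $O(e^{sL})$.

Let $i\le m$. By Lemma 5.3 and Theorem 6.1(iii), the number of rays of $\mathcal P(L)$ coded in $X_i$ is asymptotic to $e^{hL}/(hL)$. Summing over $i$ gives the asymptotic formula.

For equidistribution, fix $i\le m$, a continuous function $\psi$ on $\Lambda$, and $\epsilon>0$. The integral of $\psi$ over the flight after the marked reflection is uniformly continuous on $X$, by Lemma 3.2. It therefore differs by at most $\epsilon\tau$ from a function $\phi$ of finitely many symbols. Put
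$$\kappa=\frac{\int\phi\,d\nu_i}{\int\tau\,d\nu_i},\qquad\text{so that}\qquad\Big|\kappa-\int\psi\,d\mu_i\Big|\le\epsilon.$$

Induce $\phi-\kappa\tau$ on the full shift, and make it one-sided as above. This gives a locally Hölder function $g$ with $|g|\le C(1+|f_i|)$ and $\int g\,d\hat\nu_i=0$. By Theorem 6.1(ii), for small $\lambda>0$ and both signs,
$$P\big(-(h+\epsilon\lambda)f_i\pm\lambda g\big)<0 .$$

Write $g(\gamma)$ for the sum of $g$ over a periodic orbit $\gamma$ coded in $X_i$. Then
$$
\sum_{|g(\gamma)|\ge2\epsilon\ell(\gamma)}e^{-(h-\epsilon\lambda)\ell(\gamma)}
\le\sum_\gamma e^{-(h+\epsilon\lambda)\ell(\gamma)+\lambda|g(\gamma)|}<\infty .
$$
So all but $O(e^{(h-\epsilon\lambda)L})$ of the rays of $\mathcal P(L)$ coded in $X_i$ satisfy $|g(\gamma)|<2\epsilon\ell(\gamma)$. For these rays,
$$\Big|\int\psi\,d\delta_\gamma-\int\psi\,d\mu_i\Big|\le4\epsilon.$$
Each $X_i$ with $i\le m$ accounts asymptotically for a proportion $1/m$ of $\mathcal P(L)$. Since $\epsilon$ is arbitrary, the weak convergence follows. ∎

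*Proof of Corollary 2.3.* For $h>0$, this follows from Theorem 2.2. If $h=0$, then $h_*=0$, because Section 6.2 shows that $h=h_*$ whenever $h_*>0$. So $-s\tau$ has negative pressure for every $s>0$, and
$$\sum_\gamma e^{-s\ell(\gamma)}\le\sum_{w\in\mathcal L}W_s(w)<\infty .$$
As $\mathcal P(L)$ is nonempty for large $L$, the limit is $0$. ∎
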